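\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in, centering]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The helical maximal theorem]{An elementary proof of the sharp helical maximal theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gan, Oh and Shin recently proved that the maximal operator over the dilates of a
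smooth nondegenerate curve in $\mathbb R^n$ is bounded on $L^p(\mathbb R^n)$ for
all $p>n$. We give a short, self-contained proof, which is the same for every
$n\geq2$. It uses no decoupling theorem, no local smoothing theorem and no wave
packets. The main tools are one integration by parts, Newton's identities and a
self-improving inequality.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $n\geq2$ and $\gamma:[-1,1]\to\R^n$ is a smooth curve with
\begin{equation}\label{eq:nondeg}
 \det\big(\gamma'(s),\ldots,\gamma^{(n)}(s)\big)\neq0\qquad(-1\leq s\leq1).
\end{equation}
Given a cutoff $\chi\in C_c^\infty((-1,1))$, the averages over the dilates of
$\gamma$ and the helical maximal function are
\begin{equation}
 A_tf(x):=\int_{-1}^1f(x-t\gamma(s))\chi(s)\dd s,
 \qquad Mf(x):=\sup_{t>0}|A_tf(x)|.
\end{equation}

\begin{theorem}[Gan--Oh--Shin~\cite{GOS}]\label{thm:main}
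If $n<p\leq\infty$, then $\|Mf\|_{L^p(\R^n)}\lesssim\|f\|_{L^p(\R^n)}$.
\end{theorem}

The purpose of this paper is to give an elementary proof of this theorem.
Apart from basic Fourier analysis, we quote only the Hardy--Littlewood maximal
theorem and the classical interpolation theorems. In particular, we assume no
earlier bound for $M$.

\subsection{Previous results}

The planar case is due to Bourgain~\cite{Bou}. In $\R^3$,
Pramanik--Seeger~\cite{PS} obtained bounds for large $p$, and the full range was
reached by Ko--Lee--Oh~\cite{KLO22} and by
Beltran--Guo--Hickman--Seeger~\cite{BGHS}. In higher dimensions,
Ko--Lee--Oh~\cite{KLO23} treated $p>2n-2$; their paper also discusses the
necessity of $p>n$. The sharp local smoothing theorem of
Gan--Maldague--Oh~\cite{GMO} settled $n=4$ and gave $p>2n-4$ for $n\geq5$.
Oh--Woo~\cite{OW} lowered this exponent slightly by working on fractal subsets
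of spacetime.

Gan--Oh--Shin~\cite{GOS} then proved Theorem~\ref{thm:main}, and we know of no
other proof for $n\geq5$. They take from \cite{GMO} a plank decomposition,
multiscale $\ell^{p/2}$ estimates and an $L^4$ square function estimate. They
derive a refined decoupling inequality for the planks, which rests on the theorem
of Bourgain--Demeter--Guth~\cite{BDG}, and they prove a weighted Kakeya-type
estimate by induction on the exponent. None of these results is used below.
We do borrow several ideas, which we point out next.

\subsection{Ingredients of the proof}

\subsubsection{A Nikodym-type estimate at the exponent $n+1$}

We let the function depend on the parameter of the curve, and study
\begin{equation}
 \sup_{1\leq t\leq2}\Big|\int_{-1}^1 f_s(x-t\gamma(s))\dd s\Big|.
\end{equation}
Theorem~\ref{thm:nikodym} bounds this in $L^{n+1}$, with a loss of
$R^\varepsilon$ at frequencies up to $R$. When all the $f_s$ are equal, a
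frequency of size $R$ is in effect seen only by a set of parameters of measure
$R^{-1/n}$. This gains $R^{-1/(n(n+1))}$ in $L^{n+1}$, which is exactly what
interpolation with $L^2$ needs in order to reach every $p>n$.

Theorem~\ref{thm:nikodym} is closely related, by duality, to $L^{(n+1)/n}$ bounds
for the restricted projections $(x,t)\mapsto x-t\gamma(s)$. For $n=2$,
Harris~\cite{Har} proved a projection bound in $L^{4/3}$. In all dimensions,
Jeon--Oh~\cite{JO}, building on Gan--Guo--Wang~\cite{GGW}, proved one in $L^q$ for
some $q>1$.

\subsubsection{Self-improvement}

Let $F$ be a frequency-localized piece of the average, and let $G$ be the
average of suitable majorants $g_s\geq|f_s|$. Our main estimate controls the
quotient $|F|^{2n}/G^{n-1}$. H\"older's inequality bounds $F$ in $L^{n+1}$ by this
quotient and by $G$ in $L^{n+1}$. As $G$ is again an average of the kind being
estimated, the best constant is bounded by a smaller power of itself.

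A bound for such a quotient is a form of the refined decoupling of
Guth--Iosevich--Ou--Wang~\cite{GIOW}; see \cite{CLPY} for other weighted forms.
A quotient of this kind, followed by H\"older's inequality, appears in
\cite[Section~5.1]{GOS}. We also recall that a later version of \cite{Har}, by
Green--Harris--Ou, reaches $L^{3/2}$ by combining refined decoupling with a
self-improving argument. We cite that version from memory, and we claim no
novelty for this mechanism or for the case $n=2$ of Theorem~\ref{thm:nikodym}.

\subsubsection{Biorthogonality in place of decoupling}

To bound the quotient we need the moment curve in $\R^k$, $k\leq n$, only at the
exponent $2k$. There the square function estimate follows from
biorthogonality, as in Fefferman~\cite{Fef} and C\'ordoba~\cite{Cor} for $k=2$ and
Gressman--Guo--Pierce--Roos--Yung~\cite{GGPRY} in general.

To find these moment curves, we fix each of the numbers
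$\gamma^{(j)}(s)\cdot\xi$ up to a small relative error. This is done once, at a
cost of $R^\varepsilon$. At all but boundedly many angular scales a single
derivative then dominates, and Taylor's formula produces the curve.
Sorting frequencies by the sizes of these derivatives is familiar from
\cite{GGW,GMO,JO}, and the approximation of a thin part of a cone by a cylinder
comes from \cite{PS,BD}. As in \cite{OW,GOS}, we use an $L^\infty$ bound to lower
the exponent when $k$ drops.

\subsection{Organization of the paper}

In Section~\ref{sec:reduction} we reduce Theorem~\ref{thm:main} to
Theorem~\ref{thm:nikodym}. Section~\ref{sec:prelim} contains the biorthogonality
lemma. The quotient is estimated in Section~\ref{sec:quotient}, and the
self-improving argument is carried out in Section~\ref{sec:completion}.

\subsection{Notations}

Implicit constants may depend on $n,\gamma,\chi,p,\varepsilon$ and on fixed bump
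functions; any other dependence is shown by a subscript. We write $C_n$ for an
exponent that depends only on $n$ and may change from line to line.
We use $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\dd x$, and $m(D)$ is the
operator with multiplier $m$. Fourier transforms of bounded functions are taken
in the sense of distributions. A function with compact Fourier support is
identified with its continuous representative.

Fix $\varphi\in C_c^\infty((-2,2))$ with $\varphi=1$ on $[-1,1]$, and put
\begin{equation}
 \beta(y):=\varphi(y)-\varphi(2y),\qquad P_R:=\beta(|D|/R).
\end{equation}
For each $k$, fix a Schwartz function $\phi_k\geq0$ on $\R^k$ with
$\int\phi_k=1$ and $\supp\widehat\phi_k\subset B(0,1)$.

\subsection{Use of AI}

This paper was written by Claude, an AI model. It has not been refereed.

\section{Reduction to a Nikodym-type estimate}\label{sec:reduction}

We pass from Theorem~\ref{thm:main} to an estimate at a single frequency,
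Theorem~\ref{thm:local}, and from there to Theorem~\ref{thm:nikodym}.

\subsection{Reduction to a single frequency}

Write $M_{[a,b]}f:=\sup_{a\leq t\leq b}|A_tf|$.

\begin{theorem}\label{thm:local}
For $2<p<n+1$, $\varepsilon>0$ and $R\geq2$,
\begin{equation}
 \|M_{[1,2]}P_Rf\|_p\lesssim R^{\frac1p-\frac1n+\varepsilon}\|f\|_p.
\end{equation}
\end{theorem}

\begin{proposition}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:local}.
\end{proposition}

\begin{proof}
This is the standard Littlewood--Paley argument. Let $n<p<\infty$.
Theorem~\ref{thm:local}, interpolated if necessary with the trivial $L^\infty$
bound, gives $\|M_{[1,2]}P_Rf\|_p\lesssim R^{-\eta}\|f\|_p$ for some $\eta>0$.
Put $\widetilde P_R:=P_{R/2}+P_R+P_{2R}$, so that $P_R=P_R\widetilde P_R$.
By scaling,
\begin{equation}
 \|M_{[2^{-j},2^{1-j}]}P_{2^{j+l}}f\|_p
 \lesssim2^{-l\eta}\|\widetilde P_{2^{j+l}}f\|_p\qquad(j\in\Z,\ l\geq1).
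\end{equation}
For $t\sim2^{-j}$, the kernel of $A_t\varphi(2^{-j}|D|)$ is
$O(2^{jn}(1+2^j|x|)^{-n-1})$. Hence, for Schwartz $f$,
\begin{equation}
 Mf\lesssim M_{\rm HL}f+\sum_{l\geq1}
 \Big(\sum_{j\in\Z}\big(M_{[2^{-j},2^{1-j}]}P_{2^{j+l}}f\big)^p\Big)^{1/p},
\end{equation}
where $M_{\rm HL}$ is the Hardy--Littlewood maximal operator. Interpolation between
$p=2$ and $p=\infty$ gives $\sum_j\|\widetilde P_{2^j}f\|_p^p\lesssim\|f\|_p^p$.
Summing in $l$, we obtain $\|Mf\|_p\lesssim\|f\|_p$.

To pass to general $f$, apply this with a smooth cutoff that majorizes $|\chi|$.
By monotone convergence, the bound extends to nonnegative lower semicontinuous
functions. Every function in $L^p$ is dominated everywhere by such a function
of almost the same norm. Thus $Mf$ is defined almost everywhere, does not depend on
the representative of $f$, and obeys the bound by density. The case $p=\infty$ is
then trivial.
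\end{proof}

\subsection{Reduction to families of functions}

A \emph{family} $\ff=(f_s)_{s\in[-1,1]}$ consists of functions $f_s\in L^2(\R^n)$
such that $f_s(x)$ is jointly measurable and the norms
\begin{equation}
 \|\ff\|_2:=\Big(\int_{-1}^1\|f_s\|_2^2\dd s\Big)^{1/2},\qquad
 \|\ff\|_\infty:=\sup_s\|f_s\|_\infty
\end{equation}
are finite. Define
\begin{equation}
 \cA\ff(x,t):=\frac12\int_{-1}^1f_s(x-t\gamma(s))\dd s,\qquad
 \cN\ff(x):=\sup_{1\leq t\leq2}|\cA\ff(x,t)|.
\end{equation}

\begin{theorem}[Nikodym-type estimate]\label{thm:nikodym}
Let $\varepsilon>0$ and $R\geq2$. If $\supp\widehat f_s\subset B(0,R)$ for all
$s$, then
\begin{equation}
 \int_{\R^n}(\cN\ff)^{n+1}\lesssim R^\varepsilon\|\ff\|_\infty^{n-1}\|\ff\|_2^2.
\end{equation}
\end{theorem}

\begin{proposition}\label{prop:reduction}
Theorem~\ref{thm:local} follows from Theorem~\ref{thm:nikodym}.
\end{proposition}

The families to which we apply Theorem~\ref{thm:nikodym} come from the
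following lemma.

\begin{lemma}\label{lem:parts}
For $R\geq2$ there are multipliers $m_s^0,m_s^1$, supported in
$\{R/2\leq|\xi|\leq2R\}$, such that for all $t>0$,
\begin{equation}\label{eq:parts}
 \beta(|\xi|/R)\int_{-1}^1e^{-it\gamma(s)\cdot\xi}\chi(s)\dd s
 =\int_{-1}^1e^{-it\gamma(s)\cdot\xi}\big(m_s^0(\xi)+t^{-1}m_s^1(\xi)\big)\dd s,
\end{equation}
and such that, for $\iota=0,1$,
\begin{equation}\label{eq:multipliers}
 \sup_s\|(m_s^\iota)^\vee\|_1\lesssim\log R,\qquad
 \sup_\xi\int_{-1}^1|m_s^\iota(\xi)|\dd s\lesssim R^{-1/n}\log R.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $f\in L^2\cap L^\infty$ and put $f_s^\iota:=m_s^\iota(D)f$. By
\eqref{eq:parts},
\begin{equation}
 M_{[1,2]}P_Rf\leq2\cN\ff^0+2\cN\ff^1.
\end{equation}
By \eqref{eq:multipliers} and Plancherel's theorem,
\begin{equation}
 \|\ff^\iota\|_\infty\lesssim(\log R)\|f\|_\infty,\qquad
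 \|\ff^\iota\|_2^2\lesssim R^{-1/n}(\log R)^2\|f\|_2^2.
\end{equation}
We apply Theorem~\ref{thm:nikodym} and note that
$-\frac1{n(n+1)}=\frac1{n+1}-\frac1n$. For every set $E$ of finite measure, this gives
\begin{equation}\label{eq:restricted}
 \|M_{[1,2]}P_R\mathbf1_E\|_{n+1}
 \lesssim R^{\frac1{n+1}-\frac1n+\varepsilon}|E|^{\frac1{n+1}}.
\end{equation}

For $1\leq t\leq2$, Lemma~\ref{lem:parts} also shows that the multiplier of
$A_tP_R$ is $O(R^{-1/n}\log R)$. Replacing $\chi$ by the components of
$\chi\gamma$, we see that the multiplier of $\partial_tA_tP_R$ is
$O(R^{1-1/n}\log R)$. Hence the inequality
\begin{equation}\label{eq:ftc}
 \sup_{1\leq t\leq2}|h(t)|^2\leq|h(1)|^2+2\int_1^2|h(t)||h'(t)|\dd t
\end{equation}
yields
\begin{equation}\label{eq:L2}
 \|M_{[1,2]}P_Rf\|_2\lesssim R^{\frac12-\frac1n+\varepsilon}\|f\|_2.
\end{equation}

We now use the restricted form of the Marcinkiewicz theorem
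\cite[Theorem~1.4.19]{Gra}. If $1<p_0<p_1<\infty$ and a sublinear operator $T$
satisfies $\|T\mathbf1_E\|_{p_j}\leq B_j|E|^{1/p_j}$ for $j=0,1$, then
$\|Tf\|_p\lesssim B_0^{1-\theta}B_1^\theta\|f\|_p$ for simple $f$, where
$0<\theta<1$ and $\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1}$.
Applied to \eqref{eq:L2} and \eqref{eq:restricted}, this gives
Theorem~\ref{thm:local} for simple functions, and hence for all $f\in L^p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parts}]
Put $\sigma:=R^{-1/n}$ and define $v=v(s,\xi)\in\R^n$ by
$v_j:=\sigma^j\gamma^{(j)}(s)\cdot\xi$. By \eqref{eq:nondeg}, the linear map
$\xi\mapsto v$ is invertible, and
\begin{equation}\label{eq:vsize}
 1\lesssim|v|\lesssim R\qquad\text{when }|\xi|\sim R.
\end{equation}
Since $\gamma^{(n+1)}$ is a combination of $\gamma',\ldots,\gamma^{(n)}$ with
bounded coefficients, we have
\begin{equation}
 \sigma\partial_sv=B_sv:=(v_2,\ldots,v_n,\ell_s(v)),
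\end{equation}
where $\ell_s$ is a linear form of norm $O(\sigma)$.

Let $h(v):=v_1/|v|^2$. We set $m_s^\iota(\xi):=\beta(|\xi|/R)H_s^\iota(v(s,\xi))$, where
\begin{equation}
 H_s^0(v):=\chi(s)\frac{v_2^2+\cdots+v_n^2}{|v|^2},\qquad
 H_s^1(v):=-i\big(\sigma\chi'(s)h(v)+\chi(s)\nabla h(v)\cdot B_sv\big).
\end{equation}
Then $\chi=H_s^0(v)+\chi h(v)v_1$ and $H_s^1(v)=-i\sigma\partial_s[\chi h(v)]$. Also,
\begin{equation}
 v_1e^{-it\gamma(s)\cdot\xi}=it^{-1}\sigma\partial_se^{-it\gamma(s)\cdot\xi}.
\end{equation}
One integration by parts therefore proves \eqref{eq:parts}.

The function $H_s^\iota$ is homogeneous of degree $-\iota$ and smooth away from the
origin, uniformly in $s$ and $R$. So for $2^l\gtrsim1$, the inverse Fourier
transform of $H_s^\iota(v)\beta(2^{-l}|v|)$ has $L^1$ norm $O(1)$. This norm is
unchanged by the linear substitution $v=v(s,\xi)$. By \eqref{eq:vsize}, only
$O(\log R)$ values of $l$ contribute to $m_s^\iota$. This proves the first bound in
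\eqref{eq:multipliers}.

For the second bound, fix $\xi$ with $|\xi|\sim R$. Since $|v|\gtrsim1$,
\begin{equation}
 |m_s^\iota(\xi)|\lesssim\sigma+\sum_{j=2}^n\frac{|v_j|}{|v|}.
\end{equation}
By \eqref{eq:nondeg}, we can split $[-1,1]$ into $O(1)$ intervals $I$, on each of
which $|\gamma^{(k)}(s)\cdot\xi|\gtrsim R$ for some fixed $1\leq k\leq n$.
If $j>k$, then $|v_j|\lesssim\sigma|v_k|\leq\sigma|v|$ on $I$.
If $2\leq j\leq k$, then $v_j=\sigma\partial_sv_{j-1}$ has at most $k-j$ zeros in
$I$, by Rolle's theorem. Thus $v_{j-1}$ has at most $n$ intervals of monotonicity
in $I$, and \eqref{eq:vsize} gives
\begin{equation}
 \int_I\frac{|v_j|}{|v|}\dd s
 \lesssim\sigma\int_I\frac{|\partial_sv_{j-1}|}{1+|v_{j-1}|}\dd s
 \lesssim\sigma\log R.
\end{equation}
Summing over $j$ and $I$ completes the proof.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

We record a class of weights and a square function estimate that holds for them.

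\subsection{Tempered weights}

Given $e_1,\ldots,e_k\in\R^d$ and $y\in\R^k$, write $ye:=\sum_ly_le_l$.

\begin{definition}
A measurable function $W\geq0$ on $\R^d$ is \emph{tempered along}
$e_1,\ldots,e_k$ if
\begin{equation}\label{eq:tempered}
 W(z+ye)\lesssim(1+|y|)^{C_n}W(z)\qquad(z\in\R^d,\ y\in\R^k).
\end{equation}
\end{definition}

Whenever we use this term, the constants are uniform in all parameters.
Exchanging the two points in \eqref{eq:tempered} gives
$W(z+ye)\gtrsim(1+|y|)^{-C_n}W(z)$. Hence
\begin{equation}\label{eq:smoothing}
 \int_{\R^k}W(z-ye)\phi_k(y)\dd y\sim W(z).
\end{equation}
Averages and products of tempered functions are tempered, and so is the
reciprocal of a positive one. A function tempered along $e_1,\ldots,e_k$ is also
tempered along linear combinations of these vectors with bounded coefficients.

\subsection{Biorthogonality}

The next lemma is a version of the square function estimate in \cite{GGPRY}.
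We need only the exact moment curve, for which the proof is short.

\begin{lemma}\label{lem:square}
Let $1\leq k\leq n$, and divide $[-1,1]$ into closed intervals $U_1,\ldots,U_K$ of
length $2/K$. Let $e_1,\ldots,e_k\in\R^d$, and let $H_1,\ldots,H_K$ be bounded
functions on $\R^d$ with compact Fourier support. Suppose that for every
$\zeta\in\supp\widehat H_\nu$ there is $u\in U_\nu$ such that
\begin{equation}\label{eq:moment}
 e_l\cdot\zeta=K^nu^l+O(1)\qquad(1\leq l\leq k).
\end{equation}
If $W$ is tempered along $e_1,\ldots,e_k$, then, uniformly in $K$,
\begin{equation}
 \int_{\R^d}\Big|\sum_\nu H_\nu\Big|^{2k}W
 \lesssim\int_{\R^d}\Big(\sum_\nu|H_\nu|^2\Big)^kW.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and put $h_\nu(y):=H_\nu(z+ye)$. The Fourier support of $h_\nu$ lies within
$O(1)$ of the arc $\{K^n(u,\ldots,u^k):u\in U_\nu\}$. For
$\vec\nu=(\nu_1,\ldots,\nu_k)$, write $h_{\vec\nu}:=h_{\nu_1}\cdots h_{\nu_k}$.

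Suppose that $\int h_{\vec\nu}\overline{h_{\vec\mu}}\,\phi_k\neq0$. Then there are
$u_j\in U_{\nu_j}$ and $u_j'\in U_{\mu_j}$ with
\begin{equation}
 \sum_{j=1}^ku_j^l=\sum_{j=1}^k(u_j')^l+O(K^{-n})\qquad(1\leq l\leq k).
\end{equation}
By Newton's identities, the coefficients of $\prod_j(X-u_j)$ and
$\prod_j(X-u_j')$ differ by $O(K^{-n})$. Evaluating at $X=u_l'$, we get
$\prod_j|u_l'-u_j|\lesssim K^{-n}\leq K^{-k}$. So each $u_l'$ is within $O(1/K)$
of some $u_j$. Thus each $\vec\nu$ interacts with only $O(1)$ tuples $\vec\mu$, and
vice versa. Expanding the square and using $2|ab|\leq|a|^2+|b|^2$, we obtain
\begin{equation}
 \int\Big|\sum_\nu h_\nu\Big|^{2k}\phi_k
 =\int\Big|\sum_{\vec\nu}h_{\vec\nu}\Big|^2\phi_k
 \lesssim\sum_{\vec\nu}\int|h_{\vec\nu}|^2\phi_k
 =\int\Big(\sum_\nu|h_\nu|^2\Big)^k\phi_k.
\end{equation}
Multiply by $W(z)$, integrate in $z$, and apply \eqref{eq:smoothing} on both sides.
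\end{proof}

\section{The quotient estimate}\label{sec:quotient}

In this section we bound $|F|^{2n}/G^{n-1}$ for families that are finely localized
in frequency. Fix integers $K\geq2$ and $L\geq1$, and put $\kappa:=K^{-n}\leq1/4$.

\begin{definition}\label{def:type}
A \emph{type} is a list of real numbers $\alpha=(r_j,a_j)_{j=1}^n$ such that
\begin{equation}\label{eq:type}
 r_j\geq\kappa^{-1},\qquad |a_j|\leq3r_j,\qquad
 |a_j|\geq r_j/4\ \text{ whenever }r_j>\kappa^{-1}.
\end{equation}
Its \emph{size} is $\Lambda:=\max_jr_j$, and its frequency boxes are
\begin{equation}
 \theta_s:=\{\xi\in\R^n:|\gamma^{(j)}(s)\cdot\xi-a_j|\leq\kappa r_j,\ 1\leq j\leq n\}.
\end{equation}
\end{definition}

\begin{proposition}[Quotient estimate]\label{prop:quotient}
Fix a type of size $\Lambda\leq K^{L+n}$. Let $\ff$ and $\bg$ be families such that,
for every $s$,
\begin{enumerate}
\item[(i)] $\supp\widehat f_s\subset\theta_s$;
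\item[(ii)] $|f_s|\leq g_s\leq1$;
\item[(iii)] $g_s$ is tempered along the vectors $\gamma^{(j)}(s)/(\kappa r_j)$,
$1\leq j\leq n$.
\end{enumerate}
Then $F:=\cA\ff$ and $G:=\cA\bg$ satisfy
\begin{equation}\label{eq:quotient}
 \int_{\R^{n+1}}\frac{|F|^{2n}}{G^{n-1}}\,\frac{\mathrm dx\dd t}{1+t^2}
 \lesssim_LK^{C_n}\Lambda^{-1}\|\ff\|_2^2.
\end{equation}
\end{proposition}

Here and below, $0/0:=0$. It is essential that $C_n$ does not depend on $L$.
The factor $\Lambda^{-1}$ pays for the supremum in $t$.

\begin{corollary}\label{cor:quotient}
Under the same hypotheses,
\begin{equation}
 \int_{\R^n}\sup_{1\leq t\leq2}\frac{|F(x,t)|^{2n}}{G(x,t)^{n-1}}\dd x
 \lesssim_LK^{C_n}\|\ff\|_2^2.
\end{equation}
\end{corollary}

For both proofs, we restate the hypotheses in spacetime. Put
\begin{equation}
 \Gamma(s):=(\gamma(s),1),\qquad r_0:=\kappa^{-1},\qquad
 b_j(s):=\frac{\Gamma^{(j)}(s)}{\kappa r_j}\quad(0\leq j\leq n).
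\end{equation}
By \eqref{eq:nondeg}, the vectors $\Gamma(s),\ldots,\Gamma^{(n)}(s)$ form a basis of
$\R^{n+1}$, uniformly in $s$. Let
\begin{equation}
 F_s(x,t):=f_s(x-t\gamma(s)),\qquad G_s(x,t):=g_s(x-t\gamma(s)),\qquad
 \omega(x,t):=\frac1{1+t^2}.
\end{equation}
By (i), the Fourier support of $F_s$ lies in
\begin{equation}\label{eq:Theta}
 \Theta_s:=\{\zeta\in\R^{n+1}:\Gamma(s)\cdot\zeta=0,\
 |\Gamma^{(j)}(s)\cdot\zeta-a_j|\leq\kappa r_j\text{ for }1\leq j\leq n\}.
\end{equation}
The function $G_s$ is constant along $b_0(s)=\Gamma(s)$, while $\omega$ is constant
along $b_1(s),\ldots,b_n(s)$. Together with (iii), this shows that
\begin{equation}\label{eq:Gtempered}
 G_s\text{ and }\omega\text{ are tempered along }b_0(s),\ldots,b_n(s).
\end{equation}
In particular, each $G_s$, and hence each average of the $G_s$, is either
identically zero or everywhere positive.

\subsection{Proof of Proposition~\ref{prop:quotient}}

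We subdivide the parameter interval repeatedly into $K$ parts. In the model case
$r_1=\cdots=r_{n-1}=\kappa^{-1}$, all but boundedly many subdivisions gain
$K^{-n}$ until the intervals have length about $\Lambda^{-1/n}$, for a total gain of
about $\Lambda^{-1}$. In general a subdivision gains $K^{-k}$, where $k$ is the order
of the dominant derivative, and the total is the same.

\medskip
\noindent\textbf{Step 1. The quantity to be iterated.}
For $i\geq0$, let $\cI_i$ be the division of $[-1,1]$ into $K^i$ closed intervals
of equal length. For $I\in\cI_i$ and $1\leq k\leq n$, define
\begin{equation}
 F_I:=\frac1{|I|}\int_IF_s\dd s,\qquad G_I:=\frac1{|I|}\int_IG_s\dd s,\qquad
 E_i(k):=K^{-i}\sum_{I\in\cI_i}\int\frac{|F_I|^{2k}}{G_I^{k-1}}\,\omega.
\end{equation}
The left side of \eqref{eq:quotient} is $E_0(n)$. By (ii), $|F_I|^2\leq G_I$.
This and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:lower}
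 E_i(n)\leq\cdots\leq E_i(1)
 \leq\frac12\int_{-1}^1\Big(\int|F_s|^2\omega\Big)\dd s=\frac\pi2\|\ff\|_2^2.
\end{equation}
Let $J$ run over the $K$ intervals of $\cI_{i+1}$ inside $I\in\cI_i$. Then $F_I$ and
$G_I$ are the averages of the $F_J$ and of the $G_J$. By H\"older's inequality,
at every point,
\begin{equation}\label{eq:holder}
 \frac1{G_I^{k-1}}\Big(\frac1K\sum_J|F_J|^2\Big)^k
 \leq\frac1K\sum_J\frac{|F_J|^{2k}}{G_J^{k-1}}.
\end{equation}
Since $|F_I|^2\leq K^{-1}\sum_J|F_J|^2$, we always have
\begin{equation}\label{eq:trivial}
 E_i(k)\leq E_{i+1}(k).
\end{equation}

\medskip
\noindent\textbf{Step 2. The dominant derivative.}
Put
\begin{equation}
 \Lambda_i:=\max_{0\leq j\leq n}K^{-ij}r_j,
\end{equation}
and let $k_i$ be the smallest index attaining the maximum. Then $\Lambda_0=\Lambda$ and
\begin{equation}\label{eq:ratio}
 K^{-k_i}\Lambda_i\leq\Lambda_{i+1}.
\end{equation}
If $j>k_i$, then $K^{-(i+1)j}r_j\leq K^{-j}\Lambda_i<\Lambda_{i+1}$. Hence
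$k_{i+1}\leq k_i$. Since $\Lambda\leq K^Lr_0$, we have $k_L=0$. Let $i_*\leq L$ be the
first index with $k_{i_*}=0$, so that $\Lambda_{i_*}=r_0=K^n$.

Call $i$ \emph{good} if
\begin{equation}\label{eq:good}
 i\geq n\qquad\text{and}\qquad
 K^{-ij}r_j\leq\kappa\Lambda_i\quad\text{for all }j\neq k_i.
\end{equation}
If $i\geq n$ is not good, then $K^{-i(j-k)}r_j/r_k\in(K^{-n},1]$ for some pair
$j\neq k$. For a given pair this holds for at most $n$ values of $i$. So at most
$n+n^2(n+1)$ indices are not good.

\medskip
\noindent\textbf{Step 3. The gain at a good index.}
We claim that
\begin{equation}\label{eq:gain}
 E_i(k_i)\lesssim K^{-k_i}E_{i+1}(k_i)\qquad\text{if }i<i_*\text{ is good}.
\end{equation}
Write $k:=k_i\geq1$ and $\sigma:=K^{-i}\leq\kappa$. Since
$r_k\geq\Lambda_i>r_0$, condition \eqref{eq:type} gives $|a_k|\sim r_k$.
Thus $\sigma^k|a_k|\sim\Lambda_i$.

Fix $I\in\cI_i$ with $G_I>0$; the other intervals contribute nothing. Let $s_I$
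be its center, and define
\begin{equation}
 e_l:=\frac{(-1)^l\,l!}{\kappa a_k\sigma^l}\,\Gamma^{(k-l)}(s_I)\qquad(1\leq l\leq k).
\end{equation}
Write $s\in I$ as $s=s_I+\sigma u$ with $|u|\leq1$. Taylor's formula at $s$ gives
\begin{equation}
 \sigma^{k-l}\Gamma^{(k-l)}(s_I)
 =\sum_{j=k-l}^n\frac{(-u)^{j-k+l}}{(j-k+l)!}\,\sigma^j\Gamma^{(j)}(s)+O(\sigma^{n+1}).
\end{equation}
We expand the remainder in the basis $\Gamma(s),\ldots,\Gamma^{(n)}(s)$ and obtain
\begin{equation}\label{eq:frame}
 e_l=\frac1{\kappa a_k\sigma^k}\sum_{j=0}^nc_{l,j}\,\sigma^j\Gamma^{(j)}(s),
 \qquad c_{l,j}=O(1),\qquad c_{l,k}=u^l+O(\sigma).
\end{equation}
This identity gives both hypotheses of Lemma~\ref{lem:square}.

First, let $\zeta\in\Theta_s$. Then $\Gamma^{(k)}(s)\cdot\zeta=a_k(1+O(\kappa))$.
For $j\neq k$, \eqref{eq:type} and \eqref{eq:good} give
\begin{equation}
 |\sigma^j\Gamma^{(j)}(s)\cdot\zeta|\leq4\sigma^jr_j
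 \leq4\kappa\Lambda_i\lesssim\kappa\sigma^k|a_k|.
\end{equation}
As $\sigma\leq\kappa$, it follows that $e_l\cdot\zeta=K^nu^l+O(1)$. The Fourier
support of $F_J$ lies in the compact set $\bigcup_{s\in J}\Theta_s$, so the $K$
functions $F_J$, $J\subset I$, satisfy \eqref{eq:moment}.

Second, the coefficient of $b_j(s)$ in \eqref{eq:frame} is
$c_{l,j}\sigma^jr_j/(\sigma^ka_k)=O(1)$. By \eqref{eq:Gtempered}, the functions
$\omega$ and $G_s$, $s\in I$, are tempered along $e_1,\ldots,e_k$. Hence so are $G_I$
and $W:=\omega G_I^{1-k}$.

Lemma~\ref{lem:square} and \eqref{eq:holder} now give
\begin{equation}
 \int\frac{|F_I|^{2k}}{G_I^{k-1}}\,\omega
 \lesssim K^{-2k}\int\Big(\sum_J|F_J|^2\Big)^kW
 \leq K^{-k}\cdot\frac1K\sum_J\int\frac{|F_J|^{2k}}{G_J^{k-1}}\,\omega.
\end{equation}
Averaging over $I$ proves \eqref{eq:gain}.

\medskip
\noindent\textbf{Step 4. Iteration.}
Start from $E_0(n)$. For $i=0,\ldots,i_*-1$ in turn, lower the exponent to $k_i$ by
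\eqref{eq:lower}; this is possible because $k_i$ is nonincreasing. Then apply
\eqref{eq:gain} if $i$ is good, and \eqref{eq:trivial} otherwise. In the second
case we forgo the factor $K^{-k_i}\geq K^{-n}$, and this happens at most
$n+n^2(n+1)$ times. By \eqref{eq:lower} and \eqref{eq:ratio},
\begin{equation}
 E_0(n)\lesssim_LK^{C_n}\Big(\prod_{i<i_*}K^{-k_i}\Big)E_{i_*}(1)
 \lesssim K^{C_n}\frac{\Lambda_{i_*}}{\Lambda_0}\|\ff\|_2^2.
\end{equation}
Since $\Lambda_{i_*}=K^n$ and $\Lambda_0=\Lambda$, this is \eqref{eq:quotient}.
\qed

\subsection{Proof of Corollary~\ref{cor:quotient}}

We may assume $G>0$. The vector $e:=(0,\ldots,0,\Lambda^{-1})$ has bounded coefficients
in each basis $b_0(s),\ldots,b_n(s)$, since $\kappa r_j\leq\Lambda$. By
\eqref{eq:Gtempered}, $W:=\omega G^{1-n}$ is tempered along $e$.

By \eqref{eq:Theta}, $|\zeta|\lesssim\Lambda$ on the Fourier support of $F$. Hence
$F(z)=\int_\R F(z+ye)\rho(y)\dd y$ for a fixed Schwartz function $\rho$. For
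$z=(x,t)$, H\"older's inequality gives
\begin{equation}
 (|F|^{2n}W)(z)\lesssim\int_\R(|F|^{2n}W)(z+ye)\,(1+|y|)^{C_n}|\rho(y)|\dd y
 \lesssim\Lambda\int_\R(|F|^{2n}W)(x,t')\dd t'.
\end{equation}
Take the supremum over $1\leq t\leq2$, where $\omega\sim1$. Then integrate in $x$ and
use \eqref{eq:quotient}.
\qed

\section{Proof of Theorem~\ref{thm:nikodym}}\label{sec:completion}

Let $\mathfrak C(R)$ be the least constant such that
\begin{equation}\label{eq:best}
 \int_{\R^n}(\cN\ff)^{n+1}\leq\mathfrak C(R)\|\ff\|_2^2
\end{equation}
for all families with $\|\ff\|_\infty\leq1$ and $\supp\widehat f_s\subset B(0,R)$.
It is nondecreasing in $R$. It is finite, because $\cN\ff\leq1$ and
$\|\cN\ff\|_2^2\lesssim R\|\ff\|_2^2$ by \eqref{eq:ftc}. We will show that
\begin{equation}\label{eq:self}
 \mathfrak C(K^L)\lesssim_LK^{C_n}\,\mathfrak C(K^L)^{\frac{n-1}{2n}}
\end{equation}
for all integers $L\geq n$ and $K\geq K_0$, where $K_0$ depends only on $\gamma$.

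By finiteness, \eqref{eq:self} implies $\mathfrak C(K^L)\lesssim_LK^{2C_n}$.
Taking $K=\max\{K_0,\lceil R^{1/L}\rceil\}$, we get
$\mathfrak C(R)\lesssim_LR^{2C_n/L}$ for all $R\geq2$. As $L$ is arbitrary,
Theorem~\ref{thm:nikodym} follows by homogeneity.

To prove \eqref{eq:self}, put $R:=K^L$ and $\kappa:=K^{-n}$, and fix a family $\ff$
as in \eqref{eq:best}.

\subsection{Decomposition into types}

Choose $\psi\in C_c^\infty((-1,1))$ whose integer translates sum to one. For
$r\in\{\kappa^{-1},2\kappa^{-1},4\kappa^{-1},\ldots\}$ and $a\in\kappa r\Z$, put
\begin{equation}
 \psi_{r,a}(y):=\psi\Big(\frac{y-a}{\kappa r}\Big)\cdot
 \begin{cases}
  \varphi(y/r),&r=\kappa^{-1},\\
  \beta(y/r),&r>\kappa^{-1}.
 \end{cases}
\end{equation}
These functions sum to one on $\R$. Discard those that vanish identically. The
remaining pairs $(r,a)$ satisfy the conditions in \eqref{eq:type}, and there are
$O(\kappa^{-1})$ of them for each $r$. For a type $\alpha=(r_j,a_j)_{j=1}^n$ made of
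such pairs, define $\ff^\alpha$ by
\begin{equation}
 \widehat{f_s^\alpha}(\xi):=\widehat f_s(\xi)
 \prod_{j=1}^n\psi_{r_j,a_j}\big(\gamma^{(j)}(s)\cdot\xi\big).
\end{equation}
Then $\ff=\sum_\alpha\ff^\alpha$, and $f_s^\alpha$ has Fourier support in the box
$\theta_s$ of $\alpha$. Since $\kappa^{-1}\leq R$, only types of size
$\Lambda\lesssim R$ contribute. Their number is
\begin{equation}\label{eq:count}
 \lesssim(\kappa^{-1}\log R)^n\lesssim_LK^{n^2+n},
\end{equation}
and they satisfy $\Lambda\leq K^{L+n}$ if $K_0$ is large.

\subsection{The majorants}

Fix one of these types, and write $T_sy:=\sum_{j=1}^ny_j\gamma^{(j)}(s)/(\kappa r_j)$.
Then
\begin{equation}
 f_s^\alpha(x)=\int_{\R^n}f_s(x-T_sy)\rho_\alpha(y)\dd y,\qquad
 \widehat\rho_\alpha(\eta):=\prod_{j=1}^n\psi_{r_j,a_j}(\kappa r_j\eta_j).
\end{equation}
The function $\widehat\rho_\alpha$ is supported in a cube of side $2$, and its
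derivatives of each order are bounded uniformly in $\alpha$ and $K$. Thus
$|\rho_\alpha(y)|\lesssim(1+|y|)^{-n-1}$.

Let $w$ be the multiple of $(1+|\cdot|)^{-n-1}*\phi_n$ with integral one. Then
$\supp\widehat w\subset B(0,1)$, and $w(y)\sim(1+|y|)^{-n-1}$ by
\eqref{eq:smoothing}. Define
\begin{equation}
 g_s^\alpha(x):=\int_{\R^n}|f_s(x-T_sy)|\,w(y)\dd y.
\end{equation}
For a fixed constant $C$, we have
\begin{equation}\label{eq:majorant}
 C^{-1}|f_s^\alpha|\leq g_s^\alpha\leq1,\qquad \|g_s^\alpha\|_2\leq\|f_s\|_2,\qquad
 g_s^\alpha(x+T_sy)\lesssim(1+|y|)^{n+1}g_s^\alpha(x).
\end{equation}
The last bound follows from $w(y'+y)\lesssim(1+|y|)^{n+1}w(y')$. So
Corollary~\ref{cor:quotient} applies to $C^{-1}\ff^\alpha$ and $\bg^\alpha$.

Moreover, $|\gamma^{(j)}(s)\cdot\xi|\leq\kappa r_j\lesssim\kappa R$ for all $j$ on the
Fourier support of $g_s^\alpha$. If $K_0$ is large, this support lies in $B(0,R)$.
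So \eqref{eq:best} applies to $\bg^\alpha$.

\subsection{Applying Corollary~\ref{cor:quotient}}

Put $F:=\cA\ff^\alpha$ and $G:=\cA\bg^\alpha$. We have the pointwise identity
\begin{equation}
 |F|^{n+1}=\Big(\frac{|F|^{2n}}{G^{n-1}}\Big)^{\frac{n+1}{2n}}
 \big(G^{n+1}\big)^{\frac{n-1}{2n}}.
\end{equation}
Take the supremum in $t$ and apply H\"older's inequality in $x$. By
Corollary~\ref{cor:quotient}, \eqref{eq:best} and \eqref{eq:majorant},
\begin{equation}
\begin{aligned}
 \int(\cN\ff^\alpha)^{n+1}
 &\leq\Big(\int\sup_{1\leq t\leq2}\frac{|F|^{2n}}{G^{n-1}}\dd x\Big)^{\frac{n+1}{2n}}
 \Big(\int(\cN\bg^\alpha)^{n+1}\Big)^{\frac{n-1}{2n}}\\
 &\lesssim_LK^{C_n}\,\mathfrak C(R)^{\frac{n-1}{2n}}\|\ff\|_2^2.
\end{aligned}
\end{equation}
Finally, $\cN\ff\leq\sum_\alpha\cN\ff^\alpha$, and by \eqref{eq:count} the sum costs
only a further factor $O_L(K^{C_n})$. This proves \eqref{eq:self}, and with it
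Theorems~\ref{thm:nikodym}, \ref{thm:local} and~\ref{thm:main}.
\qed

\begin{thebibliography}{GGPRY21}

\bibitem[BGHS25]{BGHS}
D.~Beltran, S.~Guo, J.~Hickman, and A.~Seeger,
\emph{Sharp $L^p$ bounds for the helical maximal function},
Amer. J. Math. \textbf{147} (2025).

\bibitem[Bou86]{Bou}
J.~Bourgain,
\emph{Averages in the plane over convex curves and maximal operators},
J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem[BD15]{BD}
J.~Bourgain and C.~Demeter,
\emph{The proof of the $l^2$ decoupling conjecture},
Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem[BDG16]{BDG}
J.~Bourgain, C.~Demeter, and L.~Guth,
\emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees
higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem[CLPY25]{CLPY}
A.~Carbery, Z.~K.~Li, Y.~Pang, and P.-L.~Yung,
\emph{A weighted formulation of refined decoupling and inequalities of
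Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem[C\'or82]{Cor}
A.~C\'ordoba, \emph{Geometric Fourier analysis},
Ann. Inst. Fourier \textbf{32} (1982), 215--226.

\bibitem[Fef73]{Fef}
C.~Fefferman, \emph{A note on spherical summation multipliers},
Israel J. Math. \textbf{15} (1973), 44--52.

\bibitem[GGW24]{GGW}
S.~Gan, S.~Guo, and H.~Wang,
\emph{A restricted projection problem for fractal sets in $\mathbb R^n$},
Camb. J. Math. \textbf{12} (2024).

\bibitem[GMO25]{GMO}
S.~Gan, D.~Maldague, and C.~Oh,
\emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem[GOS26]{GOS}
S.~Gan, C.~Oh, and J.~Shin,
\emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem[Gra14]{Gra}
L.~Grafakos, \emph{Classical Fourier Analysis}, 3rd ed.,
Graduate Texts in Mathematics 249, Springer, 2014.

\bibitem[GGPRY21]{GGPRY}
P.~T.~Gressman, S.~Guo, L.~B.~Pierce, J.~Roos, and P.-L.~Yung,
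\emph{Reversing a philosophy: from counting to square functions and decoupling},
J. Geom. Anal. \textbf{31} (2021); arXiv:1906.05877.

\bibitem[GIOW20]{GIOW}
L.~Guth, A.~Iosevich, Y.~Ou, and H.~Wang,
\emph{On Falconer's distance set problem in the plane},
Invent. Math. \textbf{219} (2020), 779--830.

\bibitem[Har23]{Har}
T.~L.~J.~Harris,
\emph{An $L^{4/3}$ $SL_2$ Kakeya maximal inequality}, arXiv:2311.14667.

\bibitem[JO26]{JO}
S.~Jeon and C.~Oh,
\emph{Positive measure for restricted projections along smooth non-degenerate curves},
arXiv:2608.21822.

\bibitem[KLO22]{KLO22}
H.~Ko, S.~Lee, and S.~Oh,
\emph{Maximal estimates for averages over space curves},
Invent. Math. \textbf{228} (2022), 991--1035.

\bibitem[KLO23]{KLO23}
H.~Ko, S.~Lee, and S.~Oh,
\emph{Sharp smoothing properties of averages over curves},
Forum Math. Pi \textbf{11} (2023), e4.

\bibitem[OW26]{OW}
C.~Oh and J.~Woo,
\emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\geq5$},
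arXiv:2609.17466.

\bibitem[PS07]{PS}
M.~Pramanik and A.~Seeger,
\emph{$L^p$ regularity of averages over curves and bounds for associated maximal
operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\end{thebibliography}

\end{document}
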